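\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\eps}{\varepsilon}
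\newenvironment{psmall}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\title{Dilated intervals and bilinear forms with Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Pascadi's theorem that bilinear forms with Kloosterman sums of length $\sqrt{c}$ admit a power saving for every modulus $c$. The proof treats all moduli at once, and uses only orthogonality of additive characters, Cauchy--Schwarz and the divisor bound. It saves $c^{-1/24}$, compared with the original $c^{-1/700}$ and the more recent $c^{-1/32}$ of Blomer--Pascadi. With one further argument, we also recover Pascadi's factorization-dependent bound, which saves up to $c^{-1/12}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Brief background}
Let $c \in \Z_+$, $a \in (\Z/c\Z)^\times$, and let $\mI, \mJ \subset \Z$ be intervals of lengths $M, N$. Several problems about moments of $L$-functions and automorphic forms lead to the sums
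\begin{equation} \label{eq:form}
    \mB := \mathop{\sum\sum}_{\substack{m \in \mI,\, n \in \mJ \\ (m,n,c)=1}} \alpha_m \beta_n S(am,n;c),
    \qquad \text{where} \qquad
    S(m,n;c) := \sum_{x \in (\Z/c\Z)^\times} e\Big(\frac{mx+n\bar x}{c}\Big).
\end{equation}
Here $e(t) := \exp(2\pi i t)$, $\bar x$ is the inverse of $x$, and nothing is known about the complex sequences $\alpha, \beta$ beyond their $\ell^2$ norms. For $M, N \le c$, Plancherel's identity and the Weil bound give
\begin{equation} \label{eq:trivial}
    \mB \ll \|\alpha\| \|\beta\| c^{o(1)} \min\big(c, \sqrt{MNc}\big).
\end{equation}
The difficulty is to do better when $M, N \approx \sqrt{c}$, where the two estimates agree.

For prime $c$, Kowalski--Michel--Sawin \cite{KMS} saved $c^{-1/64}$ in this range using $\ell$-adic cohomology, and Shkredov \cite{Shk} obtained a smaller power from expansion in $\SL_2(\Z/c\Z)$. Blomer--Mili\'cevi\'c \cite{BM} treated suitably factorable moduli. General moduli were reached independently by Pascadi \cite{Pas} and Mili\'cevi\'c--Qin--Wu \cite{MQW}. Pascadi handles composite moduli through the representation theory of $\SL_2(\Z/c\Z)$, and combines this with \cite{KMS,BM}. The method of \cite{MQW} extends those of \cite{KMS,BM} and saves $c^{-1/100}$.

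Blomer--Pascadi \cite{BP} then saved $c^{-1/32}$. Their argument is short for primes, where it rests on Weil's bound for quadratic character sums. For general moduli, it also needs the representation theory and the main technical theorem of \cite{Pas}. For lengths up to $c^{1-\eps}$, see El-Baz--Str\"ombergsson--Wu \cite[Theorem 1.2]{ESW}, who deduce an unspecified power saving from a flattening theorem in $\SL_2(\Z/c\Z)$.

\subsection{Main results}
We prove the main theorems of \cite{Pas} from scratch. We use no form of Weil's bound, no expansion theorem, and no information about irreducible representations. The first result is a special case of Theorem \ref{thm:general-N}, and its proof is the same for every modulus.

\begin{theorem} \label{thm:general}
Suppose that $\mI = \{1, \ldots, M\}$ and $\mJ = \{1, \ldots, N\}$, with $M, N \ll c^{1/2+o(1)}$. Then, uniformly in $a, \alpha, \beta$,
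\[
    \mB \ll \|\alpha\| \|\beta\| c^{1-\frac{1}{24}+o(1)}.
\]
In particular, when $|\alpha_m| \le 1$ for all $m$,
\[
    \mathop{\sum_{m=1}^M \sum_{n=1}^N}_{(n,c)=1} \alpha_m \beta_n S(am,n;c) \ll \sqrt{M} \|\beta\| c^{1-\frac{1}{24}+o(1)}.
\]
\end{theorem}

This is \cite[Theorem 1.1]{Pas}, with $\frac{1}{24}$ in place of the exponents $\frac{1}{700}$ and $\frac{1}{276}$. The second result, a special case of Theorem \ref{thm:composite-MN}, is stronger for some composite moduli.

\begin{theorem} \label{thm:composite}
Let $d \mid c$, and let $f^2$ be the largest square dividing $cd$, with $f \in \Z_+$. For arbitrary intervals $\mI, \mJ$ of lengths $M, N \ll c^{1/2+o(1)}$, one has
\[
    \mB \ll \|\alpha\| \|\beta\| c^{1+o(1)} \left(\frac{f}{\min(c,d^2)}\right)^{\frac{1}{6}}.
\]
\end{theorem}

This is \cite[Theorem 1.2]{Pas}, without the hypothesis that $c = dd'e$ for some $d' \mid d$ and $(d,e) = 1$.

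\begin{example}
If $c = pq$ for primes $p \asymp q$, equal or not, then $d = f = p$ gives a saving of $c^{-1/12}$.
\end{example}

\begin{remark}
Like \cite[Theorem 1.1]{Pas}, Theorem \ref{thm:general} concerns initial intervals. The bound of \cite{BP} also holds for translated intervals, and we do not recover that extension for general moduli.
\end{remark}

\section{Outline}

\subsection{Structure of the paper}
Theorem \ref{thm:general} is proved in three steps.
\begin{itemize}
    \item[I] (\emph{Fourier analysis}). Section \ref{sec:fourier} writes the bilinear form as an inner product of two functions on the projective line modulo $c$.
    \item[II] (\emph{Dilation}). Section \ref{sec:dilation} bounds this inner product in terms of the probability that a five-letter word in $\SL_2(\Z/c\Z)$ has a prescribed first column. This is the main new step.
    \item[III] (\emph{Combinatorics}). Section \ref{sec:counting} estimates that probability by the divisor bound.
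\end{itemize}
For Theorem \ref{thm:composite}, Step II is replaced by Section \ref{sec:amplif}, which is not needed otherwise. Both theorems are assembled in Section \ref{sec:final}.

\subsection{The key step: Dilation}
Here is an informal sketch, with $c = p$ prime and $M = N \approx \sqrt{p}$. We have $\mB = p \langle v, w \rangle$, where $v$ and $w$ have frequencies of size $\lesssim \sqrt{p}$ in two different charts of the projective line. So $v$ is nearly fixed by $T^h$ and $w$ by $U^h$ for $|h| \lesssim \sqrt{p}$, where $T$ and $U$ are upper and lower unipotent matrices. If $v$ and $w$ were nearly parallel, then $v$ would be nearly fixed by all the words $g = U^x T^y U^z$ with $|x|, |y|, |z| \lesssim \sqrt{p}$.

These $p^{3/2}$ words have essentially distinct first columns, which lie on only $p+1$ lines. Two words whose first columns are proportional, with ratio $t$, differ by an upper triangular matrix, and this matrix dilates frequencies by $t^{\pm 2}$. But an interval of length $\sqrt{p}$ is almost disjoint from most of its dilates. So the $\approx \sqrt{p}$ vectors $gv$ attached to a line are mostly close to orthogonal, and they cannot all be close to $v$. Quantitatively, their average is smaller than $v$ by a factor of $p^{-1/8}$, and our saving is the cube root of this.

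\subsection{Comments on earlier work}
The passage from Kloosterman sums to words acting on the projective line is due to Shkredov \cite{Shk} for primes, and to Pascadi \cite{Pas} in general. Sorting matrices into cosets of the triangular subgroup, and playing the diagonal against the unipotent part, is familiar from the study of growth in $\SL_2$ following Helfgott \cite{Hel}. A H\"older step with exponents $\frac12, \frac14, \frac14$, together with a collision count in three variables, appears in \cite[\S 1.4]{BP}. There it is applied to a character sum, whereas Lemma \ref{lem:dilation} applies it to the translates of one vector. Proposition \ref{prop:count} is a relative of that count and of \cite[Proposition 6.2]{Pas}.

Section \ref{sec:amplif} follows the strategy of \cite[\S 5]{Pas}: a sixth moment is amplified by high multiplicity in an induced representation, in the tradition of Sarnak--Xue \cite{SX}. Our simplification is to write down the required eigenvectors. This removes the sifted representations, the dimension bounds and the Clifford theory.

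\section{Preliminaries}

\subsection{Analytic and arithmetic notation}
A bound $X \ll c^{o(1)} Y$ means that $X \ll_\eps c^\eps Y$ for every $\eps > 0$. The functions $\mu, \phi, \tau, \omega$ have their usual meanings. The divisor bound gives, for $r \mid c$,
\begin{equation} \label{eq:divisor}
    4^{\omega(c)} \ll c^{o(1)}, \qquad
    \#\{t \bmod r : t^2 \equiv 1\} \ll c^{o(1)}, \qquad
    \sum_{s \bmod r} (s,r) \ll c^{o(1)} r.
\end{equation}
For $1 \le X, Y \le c$ and any residue $s$, it also gives
\begin{equation} \label{eq:hyperbola}
    \#\{x, y \in \Z : 0 < |x| \le X,\ 0 < |y| \le Y,\ xy \equiv s \bmod r\} \ll c^{o(1)} \Big(1 + \frac{XY}{r}\Big),
\end{equation}
since the nonzero integer $xy$ has $O(1 + XY/r)$ possible values.

\subsection{Standard facts about the projective line}
Let $G := \GL_2(\Z/c\Z)$ and $\ee := \begin{psmall} 1 \\ 0 \end{psmall}$. The units modulo $c$ act freely, by scaling, on the column vectors $\begin{psmall} x \\ y \end{psmall} \in (\Z/c\Z)^2$ with $(x,y,c) = 1$. The orbits $[x:y]$ form the projective line $\P^1$. The group $G$ acts transitively on $\P^1$, and
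\[
    |\P^1| = c \prod_{p \mid c} \Big(1 + \frac{1}{p}\Big) \ll c^{1+o(1)}.
\]
We write $\Fix(g)$ for the number of fixed points of $g$ in $\P^1$.

If $G$ acts on a finite set $X$, then it acts unitarily on $L^2(X)$, with the counting measure, by $(gv)(x) := v(g^{-1}x)$. The trace of $g$ is its number of fixed points in $X$. Formal linear combinations $\sum_g F(g) g$ also act on $L^2(X)$, and the adjoint is $(\sum_g F(g) g)^* = \sum_g \overline{F(g)} g^{-1}$.

\section{The projective line and Kloosterman matrices} \label{sec:fourier}

\subsection{The relevant operators}
The following notation is used through Section \ref{sec:counting}.

\begin{notation} \label{not:main}
Suppose $1 \le M, N \le c$, and fix $m_0 \in \mI$, $n_0 \in \mJ$. Put
\[
    H_1 := \Big\lceil \frac{c}{6M} \Big\rceil, \qquad
    H_2 := \Big\lceil \frac{c}{6N} \Big\rceil, \qquad
    T := \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
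    U := \begin{pmatrix} 1 & 0 \\ \bar a & 1 \end{pmatrix},
\]
\[
    A := \frac{1}{H_1} \sum_{0 \le h < H_1} e\Big(\frac{m_0 h}{c}\Big) T^h, \qquad
    B := \frac{1}{H_2} \sum_{0 \le h < H_2} e\Big({-\frac{n_0 h}{c}}\Big) U^h, \qquad
    D := B^* A.
\]
To a sequence $(\alpha_m)_{m \in \mI}$, attach the function $v_\alpha \in L^2(\P^1)$ given by
\[
    v_\alpha([x:1]) := \frac{1}{\sqrt{c}} \sum_{m \in \mI} \alpha_m\, e\Big(\frac{mx}{c}\Big), \qquad x \in \Z/c\Z,
\]
and vanishing at all other points, so that $\|v_\alpha\| = \|\alpha\|$. Call $\alpha$ \emph{admissible} if $\|\alpha\| \le 1$ and $\alpha$ is supported on $(m,c) = 1$, and set
\[
    \lambda := \max_{\alpha \textnormal{ admissible}} \|D v_\alpha\|.
\]
\end{notation}

\begin{proposition}[From Kloosterman sums to averaging operators] \label{prop:fourier}
If $\alpha$ is admissible, then $Av_\alpha = v_{\alpha'}$ for an admissible $\alpha'$, and for every $\beta$ one has
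\[
    \Big| \sum_{m \in \mI} \sum_{n \in \mJ} \alpha_m \beta_n S(am,n;c) \Big| \le c \min(1, 4\lambda) \|\beta\|.
\]
\end{proposition}

\begin{proof}
Define $w([1:y]) := c^{-1/2} \sum_{n \in \mJ} \overline{\beta_n}\, e(-any/c)$, and $w := 0$ at all other points, so that $\|w\| = \|\beta\|$. We have $[x:1] = [1:y]$ exactly when $xy = 1$, and $S(m,an;c) = S(am,n;c)$. Hence
\[
    \sum_{m \in \mI} \sum_{n \in \mJ} \alpha_m \beta_n S(am,n;c) = c \langle v_\alpha, w \rangle,
\]
which is at most $c\|\beta\|$ in absolute value.

Next, $T^h[x:1] = [x+h:1]$ and $U^h[1:y] = [1:y+\bar a h]$. So $A$ multiplies the coefficient $\alpha_m$ of $v_\alpha$, and $B$ multiplies the coefficient $\overline{\beta_n}$ of $w$, by
\[
    \frac{1}{H_1} \sum_{0 \le h < H_1} e\Big(\frac{(m_0-m)h}{c}\Big)
    \qquad \text{and} \qquad
    \frac{1}{H_2} \sum_{0 \le h < H_2} e\Big(\frac{(n-n_0)h}{c}\Big),
\]
respectively. All the phases lie in $[-\frac16, \frac16]$, so these multipliers have absolute values in $[\frac12, 1]$. This proves the first claim. Dividing by the multipliers, we can also write $v_\alpha = 2Av_{\alpha''}$ and $w = 2Bw'$, with $\alpha''$ admissible and $\|w'\| \le \|\beta\|$. Thus $|\langle v_\alpha, w \rangle| = 4|\langle Dv_{\alpha''}, w' \rangle| \le 4\lambda \|\beta\|$.
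\end{proof}

\subsection{The coprimality condition}
Keeping $\mI, \mJ$ fixed, consider for each modulus the operator norms
\[
    K(c) := \max_{a} \big\| \big(S(am,n;c) \one_{(m,n,c)=1}\big)_{m,n} \big\|, \qquad
    K^*(c) := \max_{a} \big\| \big(S(am,n;c) \one_{(m,c)=1}\big)_{m,n} \big\|,
\]
where $m \in \mI$, $n \in \mJ$, and $a$ runs over the units. Then $|\mB| \le K(c) \|\alpha\| \|\beta\|$, while Proposition \ref{prop:fourier} bounds $K^*(c)$. A standard reduction connects the two; compare \cite[\S 3]{MQW}.

\begin{lemma} \label{lem:coprime}
If $X := \max(M,N) \le c$, then
\[
    K(c) \le \tau(c) \Big( 2X + \max_{c' \mid c,\ c' \ge X} K^*(c') \Big).
\]
\end{lemma}

\begin{proof}
Split the rows according to $q := (m,c)$. The condition $(m,n,c) = 1$ becomes $(n,q) = 1$.

Suppose that a prime $p \mid q$ has $p^2 \mid c$. The shift $y \mapsto y + c/p$ permutes the units and preserves $m\bar y \bmod c$. It therefore multiplies $S(am,n;c) = \sum_y e((am\bar y + ny)/c)$ by $e(n/p) \ne 1$, so this sum vanishes.

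Otherwise $q$ is square-free and coprime to $c' := c/q$, and $(m,c') = 1$. By the Chinese remainder theorem,
\[
    S(am,n;c) = S(0,n;q)\, S(a\bar q^2 m, n; c') = \mu(q)\, S(a\bar q^2 m, n; c').
\]
So the rows belonging to $q$ form a matrix of norm at most $K^*(c')$. Finally, if $c' < X$, cut each of $\mI, \mJ$ into at most $2X/c'$ intervals of length at most $c'$. Every resulting block has norm at most $c'$ by Proposition \ref{prop:fourier}, whence $K^*(c') \le 2X$.
\end{proof}

\section{The dilation and amplification arguments}

We give two bounds for $\lambda$ in terms of the following probability.

\begin{notation} \label{not:word}
Let $h_0, \ldots, h_5$ be independent random integers, uniformly distributed on $|h_i| < H_1$ for even $i$, and on $|h_i| < H_2$ for odd $i$. For $r \mid c$, put
\[
    W := U^{h_1} T^{h_2} U^{h_3} T^{h_4} U^{h_5}, \qquad\qquad
    \mP(r) := \max_{t \in (\Z/r\Z)^\times} \Pr\big( W\ee \equiv t\ee \bmod r \big).
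\]
\end{notation}

These words arise because
\begin{equation} \label{eq:AA}
    AA^* = \frac{1}{H_1} \sum_{|h| < H_1} a_h T^h, \qquad
    BB^* = \frac{1}{H_2} \sum_{|h| < H_2} b_h U^h, \qquad
    \text{with } |a_h|, |b_h| \le 1.
\end{equation}

\subsection{Dilating an interval} \label{sec:dilation}
In this subsection, $\mI = \{1, \ldots, M\}$.

\begin{lemma}[Cancellation among translates] \label{lem:dilation}
Let $\alpha$ be admissible and $v := v_\alpha$. For any function $F : \SL_2(\Z/c\Z) \to \C$ with $\sum_g |F(g)| \le 1$, one has
\[
    \Big\| \sum_g F(g)\, gv \Big\|^4 \ll c^{o(1)} (c + M^2) \sum_{\substack{g, g' \\ g\ee = g'\ee}} |F(g) F(g')|.
\]
\end{lemma}

\begin{proof}
A matrix $b \in \SL_2(\Z/c\Z)$ with $b\ee = t\ee$ has the form $\begin{psmall} t & s \\ 0 & \bar t \end{psmall}$, and sends $[x:1]$ to $[t^2x + ts : 1]$. By orthogonality of additive characters,
\begin{equation} \label{eq:kappa}
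    |\langle bv, v \rangle| = \Big| \sum_{x \bmod c} v([x:1])\, \overline{v([t^2x+ts:1])} \Big|
    \le \sum_{m \equiv t^2 m' \bmod c} |\alpha_m \alpha_{m'}| =: \kappa(t).
\end{equation}
Now expand $\kappa(t)^2$ and sum over the units $t$. The congruences $m_1 \equiv t^2 m_2$ and $m_3 \equiv t^2 m_4$ force $m_1m_4 \equiv m_2m_3$. Since the $m_i$ are units, they leave $\ll c^{o(1)}$ choices for $t$, by \eqref{eq:divisor}. Using $2xy \le x^2 + y^2$ and then \eqref{eq:hyperbola}, we get
\begin{equation} \label{eq:energy}
    \|\kappa\|^2 = \sum_t \kappa(t)^2 \ll c^{o(1)} \sum_{\substack{1 \le m_1, \ldots, m_4 \le M \\ m_1m_4 \equiv m_2m_3 \bmod c}} |\alpha_{m_1} \alpha_{m_4}|^2 \ll c^{o(1)} \Big(1 + \frac{M^2}{c}\Big).
\end{equation}

For a vector $\xi$, let $\nu(\xi) := \sum_{g\ee = \xi} |F(g)|$. For $u \in \P^1$, viewed as a set of vectors, let
\[
    \Sigma_u := \sum_{g\ee \in u} F(g)\, gv, \qquad
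    \nu_u := \sum_{\xi \in u} \nu(\xi), \qquad
    \sigma_u := \Big( \sum_{\xi \in u} \nu(\xi)^2 \Big)^{1/2}.
\]
If $g'\ee = \xi$ and $g\ee = t\xi$, then \eqref{eq:kappa} with $b = g'^{-1}g$ gives $|\langle gv, g'v \rangle| \le \kappa(t)$. Expanding the square and applying Cauchy--Schwarz in $t$, we find that
\[
    \|\Sigma_u\|^2 \le \sum_{\xi \in u} \nu(\xi) \sum_t \nu(t\xi) \kappa(t) \le \|\kappa\|\, \nu_u \sigma_u.
\]
Since $\sum_u \nu_u \le 1$, the triangle inequality and two more applications of Cauchy--Schwarz yield
\[
    \Big\| \sum_u \Sigma_u \Big\|^4
    \le \|\kappa\|^2 \Big( \sum_u \sqrt{\nu_u \sigma_u} \Big)^4
    \le \|\kappa\|^2 \Big( \sum_u \sigma_u \Big)^2
    \le \|\kappa\|^2\, |\P^1| \sum_\xi \nu(\xi)^2.
\]
The lemma now follows from \eqref{eq:energy}.
\end{proof}

\begin{proposition}[Dilation bound] \label{prop:dilation}
If $\mI = \{1, \ldots, M\}$, then
\[
    \lambda^{12} \ll c^{o(1)} (c + M^2)\, \mP(c).
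\]
\end{proposition}

\begin{proof}
Let $v = v_\alpha$ attain the maximum defining $\lambda$. By Cauchy--Schwarz,
\[
    \lambda^4 = \langle v, D^*Dv \rangle^2 \le \|D^*Dv\|^2 = \langle Dv, DD^*Dv \rangle \le \lambda \|DD^*Dv\|.
\]
By Proposition \ref{prop:fourier} we have $Av = v_{\alpha'}$ with $\alpha'$ admissible, and so
\[
    \lambda^3 \le \|DD^*Dv\| = \|B^*(AA^*)(BB^*)\, v_{\alpha'}\|.
\]
Write $B^*(AA^*)(BB^*) = \sum_g F(g) g$. Then $\sum_g |F(g)| \le 1$, since the same holds for $A$ and $B$. Moreover, by \eqref{eq:AA},
\[
    |F(g)| \le \frac{1}{H_1H_2^2}\, \#\big\{ (x,y,z) \in \Z^3 : 0 \le x < H_2,\ |y| < H_1,\ |z| < H_2,\ g = U^{-x} T^y U^z \big\}.
\]
For two such words, the equation $g\ee = g'\ee$ says that $U^{-z'} T^{-y'} U^{x'-x} T^y U^z$ fixes $\ee$. The difference $x'-x$ lies in $(-H_2, H_2)$ and takes each value at most $H_2$ times. Hence
\[
    \sum_{g\ee = g'\ee} |F(g)F(g')| \le \frac{H_2 \cdot (2H_1)^2 (2H_2)^3}{(H_1H_2^2)^2}\, \mP(c) = 32\, \mP(c),
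\]
and Lemma \ref{lem:dilation} finishes the proof.
\end{proof}

\subsection{Amplifying with explicit eigenvectors} \label{sec:amplif}
Now $\mI$ is arbitrary. For $r \mid c$, let $f_r$ be the largest integer with $f_r^2 \mid cr$. We first reprove the fixed-point estimate of \cite[Lemma 5.2]{Pas}.

\begin{lemma} \label{lem:fix}
Let $g \in G$, and let $r$ be the largest divisor of $c$ modulo which $g$ is a scalar matrix. Then $\Fix(g) \le 4^{\omega(c)} f_r$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we may take $c = p^k$ and $r = p^j$. Then $f_r = p^{k-\ell}$, where $\ell := \lceil (k-j)/2 \rceil$. Every point of $\P^1$ has the form $[x:1]$ or $[1:x]$. By symmetry, it suffices to show that the $x$ with $g[x:1] = [x:1]$ occupy at most two classes modulo $p^\ell$. We may assume $j < k$.

Such $x$ satisfy $g_{21}x^2 + (g_{22} - g_{11})x - g_{12} \equiv 0 \bmod p^k$. Dividing by $p^j$ gives
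\[
    q_2x^2 + q_1x + q_0 \equiv 0 \bmod p^{k-j}, \qquad \text{with } p \nmid (q_0, q_1, q_2).
\]
Suppose that three roots $x_1, x_2, x_3$ are distinct modulo $p^\ell$. For $i \in \{2,3\}$, the product $(x_1 - x_i)(q_2(x_1+x_i) + q_1)$ is divisible by $p^{k-j}$. As $k-j \ge 2\ell-1$, this forces $p^\ell \mid q_2(x_1+x_i) + q_1$. Subtracting, we get $p^\ell \mid q_2(x_2-x_3)$. So $p$ divides $q_2$, hence $q_1$, and hence $q_0$, a contradiction.
\end{proof}

\begin{proposition}[Amplified bound] \label{prop:amplif}
For every $d \mid c$, one has
\[
    \lambda^6 \ll c^{o(1)} d \max_{d \mid r \mid c} f_r \Big( \frac{1}{H_1} + \frac{1}{r} \Big) \mP(r).
\]
\end{proposition}

\begin{proof}
Let $L \le G$ consist of the lower triangular matrices that are scalar modulo $d$. We estimate the trace of $(D^*D)^3$ on $L^2(G/L)$ from both sides.

\emph{Lower bound.} For $j \in (\Z/d\Z)^\times$, let
\[
    \theta_j := \sum_{s \bmod d} e\Big(\frac{js}{d}\Big) \one_{[sc/d\,:\,1]} \in L^2(\P^1).
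\]
An element $g \in L$ multiplies the vector $\begin{psmall} sc/d \\ 1 \end{psmall}$ by $g_{22}$, so it fixes $\theta_j$. Also,
\begin{equation} \label{eq:theta}
    T^{c/d} \theta_j = e\Big({-\frac{j}{d}}\Big) \theta_j, \qquad\qquad
    \begin{pmatrix} t & 0 \\ 0 & 1 \end{pmatrix} \theta_j = \theta_{j\bar t} \quad \text{for } t \in (\Z/c\Z)^\times.
\end{equation}
By the second relation, the $G$-invariant space $V := \operatorname{span}\{k\theta_j : k \in G\}$ does not depend on $j$. It contains $v_\alpha$ for every admissible $\alpha$, because
\[
    v_\alpha = \frac{1}{\sqrt{c}} \sum_{m} \alpha_m \sum_{0 \le x < c/d} e\Big(\frac{mx}{c}\Big) T^x \theta_m.
\]
So $D^*D$ has an eigenvector $\psi \in V$ with eigenvalue $\Lambda \ge \lambda^2$.

Define $\psi_j(k) := \langle \psi, k\theta_j \rangle$ for $k \in G$. This is a function on $G/L$, and it is nonzero since the $k\theta_j$ span $V$. The map $\psi \mapsto \psi_j$ is linear and commutes with $G$, so $D^*D\psi_j = \Lambda\psi_j$. By \eqref{eq:theta} we have $\psi_j(kT^{c/d}) = e(j/d) \psi_j(k)$. The numbers $e(j/d)$ are distinct, so the $\phi(d)$ functions $\psi_j$ are linearly independent. Since $D^*D$ is positive semidefinite on $L^2(G/L)$, we conclude that
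\begin{equation} \label{eq:trace}
    \phi(d) \lambda^6 \le \Tr\big((D^*D)^3\big) = \Tr\big((AA^*BB^*)^3\big).
\end{equation}

\emph{Upper bound.} The lower triangular matrices form the stabilizer of $[0:1]$, in which $L$ has index $d\phi(d)$. The matrices that are scalar modulo $d$ form a normal subgroup of $G$. Thus $g$ fixes the coset $kL$ exactly when $g$ is scalar modulo $d$ and fixes $k[0:1]$, and so
\[
    \Tr(g) = d\phi(d) \Fix(g)\, \one_{g \text{ scalar mod } d}.
\]
Expanding \eqref{eq:trace} by \eqref{eq:AA}, and then applying Lemma \ref{lem:fix}, we obtain
\[
    \lambda^6 \ll d\, \E\big[ \Fix(T^{h_0}W)\, \one_{T^{h_0}W \text{ scalar mod } d} \big]
    \ll c^{o(1)} d \sum_{d \mid r \mid c} f_r \Pr\big( T^{h_0}W \text{ is scalar mod } r \big).
\]
If $T^{h_0}W \equiv tI \bmod r$, then $t^2 \equiv 1$ and $W\ee \equiv t\ee \bmod r$, and $h_0 \bmod r$ is determined by $t$ and $W$. By \eqref{eq:divisor}, the last probability is therefore $\ll c^{o(1)} (H_1^{-1} + r^{-1}) \mP(r)$. The sum over $r$ has at most $\tau(c)$ terms, and the result follows.
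\end{proof}

\section{Counting solutions in \texorpdfstring{$\SL_2(\Z/r\Z)$}{SL2(Z/rZ)}} \label{sec:counting}

One estimate for $\mP(r)$ serves both of our theorems.

\begin{proposition}[Five-letter words] \label{prop:count}
Let $r \mid c$ and $H := \min(H_1, H_2)$. Then
\[
    \mP(r) \ll c^{o(1)} \Big( \frac{1}{H_2} + \frac{1}{r} \Big) \Big( \frac{1}{H^2} + \frac{1}{r} \Big).
\]
\end{proposition}

\begin{proof}
Fix a unit $t$, and rewrite $W\ee \equiv t\ee$ as $U^{h_3} T^{h_4} U^{h_5} \ee \equiv t\, T^{-h_2} U^{-h_1} \ee$. In terms of $z := 1 + \bar a h_4h_5$ and $z' := 1 + \bar a h_1h_2$, the two coordinates read
\[
    z \equiv tz', \qquad\qquad h_3 z \equiv -h_5 - th_1 \pmod{r}.
\]
Given the other variables, the second congruence confines $h_3$ to at most one class modulo $r/(z,r)$. Hence
\begin{equation} \label{eq:expectation}
    \Pr\big( W\ee \equiv t\ee \bmod r \big) \le \E\Big[ \one_{z \equiv tz' \bmod r} \Big( \frac{1}{H_2} + \frac{(z,r)}{r} \Big) \Big].
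\end{equation}
Put $\eta := (H_1H_2)^{-1} + r^{-1}$. By \eqref{eq:hyperbola}, every residue $s$ satisfies
\begin{equation} \label{eq:flat}
    \Pr\big( z \equiv s \bmod r,\ h_4h_5 \ne 0 \big) \ll c^{o(1)} \eta.
\end{equation}
Since $z = 1$ when $h_4h_5 = 0$, this and \eqref{eq:divisor} give $\E[(z,r)] \ll c^{o(1)} \eta r$. The same estimates hold for $z'$.

Consider the contribution of $h_4h_5 \ne 0$ to \eqref{eq:expectation}. As $t$ is a unit, we may replace $(z,r)$ by $(z',r)$. Averaging first over $h_4, h_5$ by \eqref{eq:flat}, we bound this contribution by
\[
    \ll c^{o(1)} \eta\, \E\Big[ \frac{1}{H_2} + \frac{(z',r)}{r} \Big]
    \ll c^{o(1)} \eta \Big( \frac{1}{H_2} + \eta \Big)
    \ll c^{o(1)} \Big( \frac{1}{H^2} + \frac{1}{r} \Big) \Big( \frac{1}{H_2} + \frac{1}{r} \Big).
\]
The case $h_1h_2 \ne 0$ is symmetric. The remaining event $h_1h_2 = h_4h_5 = 0$ has probability $O(H^{-2})$ and forces $z = 1$, so it contributes $O(H^{-2}(H_2^{-1} + r^{-1}))$.
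\end{proof}

\section{Bilinear forms with Kloosterman sums} \label{sec:final}

It remains to combine the estimates above, using $H_1^{-1} \le 6M/c$ and $H_2^{-1} \le 6N/c$.

\subsection{General moduli}

\begin{theorem} \label{thm:general-N}
If $1 \le N \le c$ and $\mI = \mJ = \{1, \ldots, N\}$, then
\[
    \mB \ll \|\alpha\| \|\beta\| c^{1+o(1)} \left( \frac{N}{c} + \frac{N^5}{c^3} \right)^{\frac{1}{12}}.
\]
\end{theorem}

\begin{remark}
This improves on \eqref{eq:trivial} for $c^{5/11+\eps} < N < c^{3/5-\eps}$. The corresponding range in \cite{BP} is $c^{13/28+\eps} < N < c^{7/12-\eps}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:general-N}]
Propositions \ref{prop:dilation} and \ref{prop:count}, with $M = N$ and $r = c$, give
\[
    \lambda^{12} \ll c^{o(1)} (c + N^2)\, \frac{N}{c} \Big( \frac{N^2}{c^2} + \frac{1}{c} \Big) \ll c^{o(1)} \Big( \frac{N}{c} + \frac{N^5}{c^3} \Big).
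\]
By Proposition \ref{prop:fourier}, it follows that
\[
    K^*(c) \ll c^{o(1)} \big( Nc^{11} + N^5c^9 \big)^{1/12}
\]
for every modulus $c \ge N$. The last factor increases with $c$ and is at least $N$. So Lemma \ref{lem:coprime} gives the same bound for $K(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Extending the sequences by zeros, we may assume $M = N$. We may also assume that $c$ is large, so that $N \le c$. Theorem \ref{thm:general-N} then gives the first bound. For the second, apply the first with $\beta_n \one_{(n,c)=1}$ in place of $\beta_n$.
\end{proof}

\subsection{Composite moduli}
The next bound is that of \cite[Theorem 7.1]{Pas}, now for an arbitrary divisor $d$.

\begin{theorem} \label{thm:composite-MN}
Let $d$ and $f$ be as in Theorem \ref{thm:composite}. For arbitrary intervals $\mI, \mJ$ of lengths $M, N$ with $1 \le N \le M \le c$, one has
\[
    \mB \ll \|\alpha\| \|\beta\| c^{1+o(1)} \left( \frac{dM^3N}{c^3} + \frac{fM^2}{c^2} + \frac{f}{d^2} \right)^{\frac{1}{6}}.
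\]
\end{theorem}

\begin{proof}
Put $x := M/c$ and $y := N/c$, so that $y \le x \le 1$. Propositions \ref{prop:amplif} and \ref{prop:count} give
\[
    \lambda^6 \ll c^{o(1)} d \max_{d \mid r \mid c} f_r \Big( x + \frac{1}{r} \Big) \Big( y + \frac{1}{r} \Big) \Big( x^2 + \frac{1}{r} \Big)
    \ll c^{o(1)} d \max_{d \mid r \mid c} f_r \Big( x^3y + \frac{x^2}{r} + \frac{1}{r^3} \Big).
\]
In the second step we used that $(x + r^{-1})(y + r^{-1})$ is at most $xy + 3r^{-1}$, and also at most $2x^2 + 2r^{-2}$.

If $p^k \| c$ and $p^j \| r$, then the exponent of $p$ in $f_r/r$ is $\lfloor (k-j)/2 \rfloor$, which does not increase with $j$. Thus $f_r/r \le f/d$ whenever $d \mid r \mid c$. Since also $f_r \le c$, we get
\[
    \lambda^6 \ll c^{o(1)} \Big( dc\,x^3y + fx^2 + \frac{f}{d^2} \Big).
\]
By Proposition \ref{prop:fourier}, for every modulus $c \ge M$ and every $d \mid c$,
\[
    K^*(c) \ll c^{o(1)} \Big( dM^3Nc^3 + fM^2c^4 + fc^4 (c/d)^2 \Big)^{1/6}.
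\]
The last factor is at least $M$. If we replace $c$ by a divisor $c' \ge M$, and $d$ by $(d,c')$, then none of $c$, $d$, $f$, $c/d$ increases. So Lemma \ref{lem:coprime} gives the same bound for $K(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:composite}]
As before, we may assume $M = N \le c$. The expression in parentheses in Theorem \ref{thm:composite-MN} is then $\ll c^{o(1)} (d/c + f/c + f/d^2)$. Since $d^2 \mid cd$, we have $d \le f$, and the result follows.
\end{proof}

\end{document}
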